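\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\centering\large\scshape}{\thesection.}{.5em}{}
\titleformat{\subsection}{\large}{\thesubsection.}{.5em}{\bfseries}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
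\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\begin{center}
{\large\bf THE TENTH MOMENT OF AUTOMORPHIC $L$-FUNCTIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.5em}

\begin{abstract}
We prove an asymptotic formula with a power saving for the tenth moment of the $L$-functions of holomorphic newforms on $\Gamma_1(q)$, averaged over squarefree levels $q$ and over a short stretch of the critical line. The main term is the full one predicted by Conrey, Farmer, Keating, Rubinstein and Snaith. At the central point we obtain an upper bound of the conjectured order. Both results are unconditional.
\end{abstract}

\section{Introduction}

Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} conjectured an asymptotic formula for every integral moment of a family of $L$-functions. In the classical families on $GL_1$ and $GL_2$, the conjecture has been checked only for the first few moments. Here we establish it for the tenth moment of the holomorphic newforms of fixed weight, varying level and arbitrary nebentypus.

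Fix an integer $k\geq3$, and let $q$ be squarefree. Let $\mathcal H^*_\chi$ be the set of newforms in $S_k(\Gamma_0(q),\chi)$. For $f\in\mathcal H_\chi^*$ with Hecke eigenvalues $\lambda_f(n)$, put $L(f,s)=\sum\lambda_f(n)n^{-s}$ and
\[
\Lambda(f,\half+s)=\gamma_q(s)L(f,\half+s),\qquad \gamma_q(s)=\Big(\frac q{4\pi^2}\Big)^{s/2}\Gamma\Big(s+\frac k2\Big).
\]
Then $\Lambda(f,\half+s)=\epsilon_f\Lambda(\bar f,\half-s)$ with $|\epsilon_f|=1$. The harmonic average over the newforms on $\Gamma_1(q)$ is
\[
\E_q[X]=\frac{2}{\phi(q)}\sum_{\substack{\chi\,(q)\\ \chi(-1)=(-1)^k}}\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in\mathcal H^*_\chi}\frac{X(f)}{\|f\|^2},
\]
where the Petersson norm is taken on $\Gamma_0(q)\backslash\mathbb H$.

For prime $q$, Djankovi\'c \cite{Dj} deduced the bound $q^\ep$ for the sixth moment from the large sieve of Iwaniec and Xiaoqing Li \cite{IL}. Chandee and Xiannan Li \cite{CL6} evaluated $\E_q\int|\Lambda(f,\half+it)|^6\,dt$ with a power saving, and Stucky \cite{St} proved the sharp bound $\E_q|L(f,\half)|^6\ll(\log q)^9$. Chandee and Li \cite{CL8} also bounded the eighth moment by $q^\ep$. For Dirichlet $L$-functions averaged over the modulus and over $t$, the sixth moment was evaluated by Conrey, Iwaniec and Soundararajan \cite{CIS}, and the leading term of the eighth by Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR}. We know of no earlier asymptotic formula for the tenth moment of a family on $GL_1$ or $GL_2$ over $\mathbb Q$.

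To state the prediction, for $\bs\in\mathbb C^{10}$ let
\[
F_q(\bs)=\E_q\Big[\prod_{i\leq5}\Lambda(f,\half+s_i)\prod_{j>5}\Lambda(\bar f,\half-s_j)\Big].
\]
By the functional equation, $F_q$ is symmetric in all ten variables. For $\bu,\bv\in\mathbb C^5$ let $\mathcal Z_q(\bu,\bv)=\prod_p\mathcal Z_{q,p}$, where
\begin{equation}\label{eq:local}
\mathcal Z_{q,p}=\begin{cases}\displaystyle\int_{U(2)}\prod_{i=1}^5\det(1-p^{-\frac12-u_i}g)^{-1}\det(1-p^{-\frac12-v_i}\bar g)^{-1}\,dg&\text{if }p\nmid q,\\[1em]
\displaystyle\sum_{m\geq0}\Big(\frac{p-2}{p-1}+\frac1{p^{m+1}}\Big)h_mh_m'&\text{if }p\mid q.\end{cases}
\end{equation}
Here $h_m$ and $h_m'$ are the complete symmetric polynomials of degree $m$ in the $p^{-1/2-u_i}$ and the $p^{-1/2-v_i}$ respectively. The quotient $\mathcal Z_q(\bu,\bv)/\prod_{i,j}\zeta(1+u_i+v_j)$ is an absolutely convergent Euler product for $\Re u_i,\Re v_j\geq-\frac1{10}$, bounded uniformly in $q$. The recipe of \cite{CFKRS} approximates $F_q$ by
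\[
\mathcal C_q(\bs)=\sum_{\substack{I\subset\{1,\dots,10\}\\|I|=5}}\mathcal D_{q,I}(\bs),\qquad
\mathcal D_{q,I}(\bs)=\mathcal Z_q\big((s_i)_{i\in I},(-s_j)_{j\notin I}\big)\prod_{i\in I}\gamma_q(s_i)\prod_{j\notin I}\gamma_q(-s_j).
\]
This function is symmetric and has at most simple poles along $s_i=s_j$. It is therefore holomorphic for $|\Re s_i|\leq\frac1{10}$. We write $\sum^\flat$ for a sum over squarefree integers.

\begin{thm}\label{thm:Main}
Let $k\geq3$. There is an absolute constant $\delta>0$ such that, uniformly for $|z_1|,\dots,|z_{10}|\leq1/\log Q$ as $Q\to\infty$,
\[
\sumflat_{q\leq Q}\int_{-\infty}^\infty F_q(\bz+it)\,dt=\sumflat_{q\leq Q}\int_{-\infty}^\infty\mathcal C_q(\bz+it)\,dt+O(Q^{1-\delta}).
\]
\end{thm}

At $\bz=0$, the standard evaluation of the sum over $I$ (see \cite{CFKRS}) turns this into
\[
\sumflat_{q\leq Q}\E_q\int_{-\infty}^\infty|\Lambda(f,\half+it)|^{10}\,dt\sim701149020\sumflat_{q\leq Q}\mathfrak a(q)\frac{(\log q)^{25}}{25!}\int_{-\infty}^\infty|\Gamma(\tfrac k2+it)|^{10}\,dt,
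\]
where $\mathfrak a(q)=\prod_p(1-1/p)^{25}\mathcal Z_{q,p}(0,0)\asymp1$. The proof also gives the analogue of Stucky's theorem for the tenth moment, with no integral over $t$.

\begin{thm}\label{thm:Central}
Let $k\geq3$. Then $\displaystyle\sumflat_{q\leq Q}\E_q|L(f,\half)|^{10}\ll Q(\log Q)^{25}$.
\end{thm}

We do not obtain an asymptotic formula at the central point, and we have not optimized $\delta$.

The Dirichlet polynomials in this problem have length $q^{5/2}$, which exceeds the square of the conductor. Their off-diagonal terms should therefore contain the ``two-swap'' terms of the recipe. The work of \cite{BT,CF,CR} on long Dirichlet polynomials reaches the one-swap terms. We compute neither kind directly. Instead we multiply the moment by the Vandermonde determinant of the shifts before cutting it into pieces, after which only upper bounds for off-diagonal terms are needed. Cancelling poles by a polynomial factor is a familiar device, used for instance in \cite{CL6,CIS}; here it removes the off-diagonal main terms altogether. Our formula for the off-diagonal terms is a variant of that of Iwaniec and Li \cite{IL}, which is also used in \cite{CL6,St}. The main external inputs for the upper bounds are Young's large sieve for rationals \cite{Young} and the Weyl bound of Petrow and Young \cite{PY}.

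\subsection{Notation}
Bold letters denote vectors, and $\bz+it$, $\mathbf n/\bX$ are formed coordinatewise. We write $q\sim Q$ for $Q<q\leq2Q$. A star restricts a sum to reduced residues or to primitive characters. The number $\ep>0$ is fixed and arbitrarily small, and $A\lesssim B$ means $A\ll Q^{O(\ep)}B$. A quantity is \emph{negligible} if it is $O(Q^{-A})$ for every $A$. We put $\Delta(\bs)=\prod_{i<j}(s_i-s_j)$ in any number of variables. We write $\partial_y=y\frac{\partial}{\partial y}$, and $\partial_i$ is this operator in the $i$th argument of a function. We fix a smooth $\psi\geq0$ supported on $[\half,2]$ with $\sum_{j\in\Z}\psi(y/2^j)=1$ for $y>0$. Finally $J(x)=J_{k-1}(4\pi\sqrt x)$. Since $k\geq3$,
\begin{equation}\label{eq:Bessel}
\partial_x^jJ(x)\ll\min(1,x)(1+\sqrt x)^j,\qquad J(x)=x^{-\frac14}\sum_\pm J_\pm(x)e(\pm2\sqrt x)\quad(x\gg1),
\end{equation}
where $\partial_x^jJ_\pm\ll1$.

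\section{Outline of the Paper}

In Section \ref{sec:AFE} we take the Fourier transform of $\Delta(\bs)F_q(\bs)$ in all ten variables. This replaces each $L$-function by a smooth sum of prescribed length. By symmetry we may arrange the ten sums so that they are as short as possible. For this arrangement we show that only the diagonal contributes. The $252$ terms of $\mathcal C_q$ then arise from the $252$ possible arrangements. In Section \ref{sec:Diagonal} we remove the oldforms and identify the diagonal.

In Section \ref{sec:Off} we transform the off-diagonal terms. In the critical range they are roughly
\[
Q^{-\frac32}\sum_{t\asymp Q^{3/2}}\ \sum_{h\asymp Q^{1/2}}\Big|\sum_{m_1,\dots,m_5\asymp Q^{1/2}}\frac{S(h,m_1\cdots m_5;t)}{\sqrt{tm_1\cdots m_5}}\,W\Big(\frac{\mathbf m}{\sqrt Q}\Big)\Big|^2,
\]
and we need the bound $Q^{1-\delta}$. Even an optimal large sieve for arbitrary coefficients would give only $Q$. We prove the bound $Q^{1/2+\ep}$, which is square-root cancellation in the inner sum.

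To do this, put $d=m_3m_4m_5$. Poisson summation in $m_1,m_2$ replaces the Kloosterman sum by a sum over $h'$ of a weighted count of the divisors $\ell$ of the determinant $hd-h't$. Thus we meet the congruence $h/t\equiv h'/d\pmod\ell$ between rationals, to which Young's large sieve applies. Two kinds of terms are beyond its reach: characters of small conductor, and vectors $(d,h')$ lying on a single ray. These would normally produce main terms. The Vandermonde determinant, which has become a differential operator acting on the weight, makes both small. This argument occupies Section \ref{sec:Sup}. A simpler mean value estimate, needed in the other ranges, is proved in Section \ref{sec:Mean}.

\section{Reduction to Balanced Sums}\label{sec:AFE}

Let $q\sim Q$. For $\bx\in\mathbb R^{10}$ put
\begin{equation}\label{eq:Phi}
\Phi_q(\bx)=\frac1{(2\pi i)^{10}}\int_{\Re\bs=0}\Delta(\bs)F_q(\bs)e^{-\bs\cdot\bx}\,d\bs,
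\end{equation}
and define $\Psi_{q,I}$ in the same way from $\mathcal D_{q,I}$. The factor $\Delta$ cancels the poles of $\mathcal D_{q,I}$. Moving each contour to $\Re s_i=\pm\frac1{10}$ gives
\begin{equation}\label{eq:Psi}
\Psi_{q,I}(\bx)\ll\exp\Big(-\frac1{10}\sum_{i\in I}|x_i-\half\log q|-\frac1{10}\sum_{j\notin I}|x_j+\half\log q|\Big).
\end{equation}
Both $\Phi_q$ and $\sum_I\Psi_{q,I}$ are antisymmetric, so we may suppose that $x_1\geq\dots\geq x_{10}$. Then $\Psi_{q,I}(\bx)\ll q^{-1/10}$ unless $I=I_0=\{1,\dots,5\}$. Put
\[
X_i=\sqrt Q\,e^{-x_i}\quad(i\leq5),\qquad X_j=\sqrt Q\,e^{x_j}\quad(j>5),
\]
so that
\begin{equation}\label{eq:sorted}
X_iX_j\leq Q\quad(i\leq5<j),\qquad X_6\cdots X_{10}=e^{x_1+\dots+x_{10}}X_1\cdots X_5.
\end{equation}
With $V(y)=(2\pi y)^{k/2}e^{-2\pi y}$, opening the Dirichlet series gives
\begin{equation}\label{eq:PhiSum}
\Phi_q(\bx)=\E_q\sum_{\mathbf n}\frac{\lambda_f(n_1)\cdots\lambda_f(n_5)\overline{\lambda_f(n_6)\cdots\lambda_f(n_{10})}}{\sqrt{n_1\cdots n_{10}}}\,\mathcal V\Big(\sqrt{\frac Qq}\,\frac{\mathbf n}{\bX}\Big),
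\end{equation}
where $\mathcal V(\mathbf y)=\Delta(-\partial_1,\dots,-\partial_5,\partial_6,\dots,\partial_{10})\prod_iV(y_i)$. For $\max|x_i|>\log Q$ this is negligible and decays faster than exponentially. The rest of the paper proves the following.

\begin{prop}\label{prop:Pointwise}
There is an absolute constant $\eta>0$ such that, whenever $x_1\geq\dots\geq x_{10}$ and $|x_1+\dots+x_{10}|\leq\eta\log Q$,
\[
\sumflat_{q\sim Q}\big(\Phi_q(\bx)-\Psi_{q,I_0}(\bx)\big)\ll Q^{1-\eta/8}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:Main} and \ref{thm:Central}]
It suffices to treat $q\sim Q$. Since $\Delta(\bz+it)=\Delta(\bz)$, Fourier inversion gives
\begin{equation}\label{eq:Inversion}
\Delta(\bz)\int F_q(\bz+it)\,dt=2\pi\int_{x_1+\dots+x_{10}=0}\Phi_q(\bx)e^{\bz\cdot\bx}\,dx_1\cdots dx_9,
\end{equation}
and likewise for $\mathcal C_q$ and $\sum_I\Psi_{q,I}$. Let $\bz\ll1/\log Q$. We use Proposition \ref{prop:Pointwise} for $\max|x_i|\leq\log Q$, and \eqref{eq:Psi} and \eqref{eq:PhiSum} elsewhere. For some absolute $\delta>0$, this gives
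\[
\Delta(\bz)\sumflat_{q\sim Q}\int(F_q-\mathcal C_q)(\bz+it)\,dt\ll Q^{1-2\delta}.
\]
On the torus $|z_j|=j/\log Q$ we have $|\Delta(\bz)|\geq(\log Q)^{-45}$. The sum over $q$ is holomorphic in $\bz$, so Theorem \ref{thm:Main} follows from the maximum principle.

Next choose a Schwartz function $H\geq0$, with $H\geq1$ on $[-1,1]$, such that $\int H(t)e^{ity}dt$ vanishes for $|y|>\eta$. If we insert $H(t\log Q)$ on the left of \eqref{eq:Inversion}, the right side becomes an integral over $|x_1+\dots+x_{10}|\leq\eta\log Q$ with a bounded weight. Hence Theorem \ref{thm:Main} remains true with this factor. The maximum principle on the same torus gives $\mathcal C_q(\bz+it)\ll(\log Q)^{25}$. Taking $z_i=\sigma$ for $i\leq5$ and $z_j=-\sigma$ for $j>5$, we get
\[
\sumflat_{q\sim Q}\E_q\int_{|t|\leq1/\log Q}|\Lambda(f,\half+\sigma+it)|^{10}\,dt\ll Q(\log Q)^{24}\qquad(|\sigma|\leq1/\log Q).
\]
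Since $|\Lambda(f,\half)|^{10}$ is at most the mean of $|\Lambda(f,\half+s)|^{10}$ over the disc $|s|\leq1/\log Q$, Theorem \ref{thm:Central} follows.
\end{proof}

\section{Orthogonality and the Diagonal Contribution}\label{sec:Diagonal}

\subsection{Admissible Coefficients}
Consider the algebra spanned by symbols $[b,m]$, for $b,m\geq1$, with the Hecke multiplication
\[
[b,m][b',m']=\sum_{g\mid(m,m')}[bb'g,\,mm'/g^2].
\]
We identify a finitely supported sequence $\alpha(b,m)$ with $\sum\alpha(b,m)[b,m]$. If $f=\sum\lambda_f(m)m^{(k-1)/2}e(mz)$ is any cusp form with nebentypus $\chi$, we put $\alpha(f)=\sum\alpha(b,m)\chi(b)\lambda_f(m)$. For a newform this is multiplicative in $\alpha$. We also use the model in which $\chi(p)=\det g_p$ and $\lambda(p^m)=\operatorname{tr}\operatorname{Sym}^mg_p$, with independent Haar distributed $g_p\in U(2)$. We denote its expectation by $\E_\infty$. In this model the $[b,m]$ are orthonormal, so $\E_\infty[\bar\alpha\beta]=\sum\overline{\alpha(b,m)}\beta(b,m)$.

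Let $\cL(\bu)=\prod_{i=1}^5\sum_n[1,n]n^{-1/2-u_i}$. By Cauchy's identity its Euler factor is
\begin{equation}\label{eq:Cauchy}
\cL_p=\sum_{b,m\geq0}s_{m+b,b}\,[p^b,p^m],\qquad s_{a,b}=h_ah_b-h_{a+1}h_{b-1}.
\end{equation}

A \emph{Vandermonde weight} is a function $W=\Delta(\partial_1,\dots,\partial_5)W_0$, where $W_0$ is smooth, is supported on $[\half,2]^5$, and has each derivative $O(1)$. For such a $W$ and $\bX=(X_1,\dots,X_5)$, put
\[
a_\bX(m)=(X_1\cdots X_5)^{-\frac12}\sum_{m_1\cdots m_5=m}W(\mathbf m/\bX),
\]
and let $a_\bX$ vanish at non-integers. We call $\alpha$ \emph{$(N,Y)$-admissible} if there is a Vandermonde weight with the following property. For every $b$, the sequence $m\mapsto\alpha(b,m)$ is a linear combination, with coefficients of total size $\lesssim1$, of sequences
\[
(b^2d)^{-\frac12}a_\bX(m/d),\qquad d\in\mathbb N,\quad b^2dX_1\cdots X_5=N,\quad X_i\leq Y.
\]
Such an $\alpha$ is supported on $b^2m\asymp N$ and satisfies $\alpha(b,m)\lesssim N^{-1/2}$. In particular $\E_\infty|\alpha|^2\lesssim1$.

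M\"obius inversion in each variable gives
\begin{equation}\label{eq:nu}
\mathbf 1(g\mid m_1\cdots m_j)=\sum_{g_i\mid m_i}\nu_g(g_1,\dots,g_j),
\end{equation}
where $\nu_g$ is supported on $g_i\mid g$ and $g\mid g_1\cdots g_j$, and $\sum|\nu_g|\ll g^{o(1)}$. Consequently, if $\alpha$ is $(N,Y)$-admissible, then $m\mapsto\alpha(b,gm)$ is a combination, with coefficients of total size $\lesssim1$, of sequences
\begin{equation}\label{eq:bg}
(b^2gd)^{-\frac12}a_\bX(m/d),\qquad b^2gdX_1\cdots X_5=N,\quad X_i\leq Y.
\end{equation}

\begin{lem}\label{lem:Admissible}
Let $W$ be a Vandermonde weight, let $X_i\leq Y$, and put $N=X_1\cdots X_5$. Suppose that $N,b_0,m_0\leq Q^{O(1)}$. Then
\[
(b_0^2m_0N)^{-\frac12}\,[b_0,m_0]\sum_{\mathbf n}W(\mathbf n/\bX)\,[1,n_1]\cdots[1,n_5]
\]
is $(b_0^2m_0N,Y)$-admissible.
\end{lem}

\begin{proof}
First let $b_0=m_0=1$, and write $y_i=p^{-1/2-u_i}$. By \eqref{eq:Cauchy} and the linear recurrence for $h_m$,
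\[
\sum_{m\geq0}s_{m+b,b}T^m=\Pi_b(T)\sum_{m\geq0}h_mT^m,
\]
where $\Pi_b$ is a polynomial of degree at most $4$ and $\Pi_0=1$. The coefficient of $T^j$ in $\Pi_b$ is homogeneous of degree $2b+j$ in the $y_i$, with coefficients of total size $(b+1)^{O(1)}$. Taking the product over $p$, we find that the coefficient of $[b,m]$ is a combination, with coefficients of total size $b^{o(1)}$, of sums
\[
N^{-\frac12}\sum_{dm_1\cdots m_5=m}W(g_1m_1/X_1,\dots,g_5m_5/X_5),\qquad g_1\cdots g_5=b^2d.
\]
This is the required form. The general case follows from \eqref{eq:bg} and the multiplication rule.
\end{proof}

Let $\mathcal F_q(\alpha,\beta)$ be defined like $\E_q[\overline{\alpha(f)}\beta(f)]$, but with $f$ running over an orthogonal basis of the whole of $S_k(\Gamma_0(q),\chi)$. Put $\alpha_g(b,m)=\alpha(gb,m)$ and
\[
\cT_q(\alpha,\beta)=\sum_{g\mid q}\mathcal F_{q/g}(\alpha_g,\beta_g).
\]
The sum over $g$ serves to remove the condition $(b,q)=1$ from Petersson's formula. Our estimate for the off-diagonal terms is the following, which we prove in Section \ref{sec:Off}.

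\begin{prop}\label{prop:Off}
Let $1\leq N\leq Q^{5/2}$, $Y=\min(N,QN^{-1/5})$ and $1\leq Z\leq Q$. Let $\alpha$ be $(N_1,ZY)$-admissible and $\beta$ be $(N_2,ZY)$-admissible, with $N_1,N_2\leq ZN$. Then for $e,|\tau|\leq Z$,
\[
\sumflat_{\substack{q\sim Q\\(q,e)=1}}q^{i\tau}\big(\cT_q(\alpha,\beta)-\E_\infty[\bar\alpha\beta]\big)\lesssim Z^{O(1)}Q^{\frac{47}{48}}\Big(\frac{N^2}{N_1N_2}\Big)^{\frac14}.
\]
\end{prop}

We now bring \eqref{eq:PhiSum} into this form. We have $\mathcal V=\Delta(\partial_1,\dots,\partial_5)\Delta(\partial_6,\dots,\partial_{10})\mathcal V_1$, where $\mathcal V_1$ is a finite combination of products $\prod_i(\partial^{j_i}V)(y_i)$. Insert partitions of unity $\psi(n_i/\mu_iX_i)$, with dyadic $\mu_i$, into $\mathcal V_1$ \emph{before} applying the two operators, and separate $q$ by Mellin inversion. The operators commute with multiplication by $(n_1\cdots n_{10})^{-1/2}$. By Lemma \ref{lem:Admissible}, the sum over $\mathbf n$ becomes a superposition of terms
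\begin{equation}\label{eq:Pieces}
q^{i\tau}\,\overline{\alpha(f)}\beta(f)\qquad\text{with weights}\quad\ll(1+|\tau|)^{-A}\prod_{i=1}^{10}\mu_i^{3/2}(1+\mu_i)^{-A},
\end{equation}
where $\alpha,\beta$ are admissible with $N_1=\prod_{j>5}\mu_jX_j$ and $N_2=\prod_{i\leq5}\mu_iX_i$. With negligible error, $\mu_i,|\tau|\leq Q^\ep$ and $X_i\gtrsim1$.

Suppose that $|x_1+\dots+x_{10}|\leq\eta\log Q$, and let $N$ be the point of $[1,Q^{5/2}]$ nearest to $X_1\cdots X_5$. Up to factors $Q^{O(\eta+\ep)}$, \eqref{eq:sorted} shows that both $X_1\cdots X_5$ and $X_6\cdots X_{10}$ equal $N$. Each group of five then contains a length at least $N^{1/5}$, so every $X_i$ is at most $\min(N,QN^{-1/5})$, again up to such factors. Thus Proposition \ref{prop:Off} applies with $Z=Q^{O(\eta+\ep)}$, and with $Z=Q^{O(\ep)}$ if $\sum x_i=0$. The factor $(N^2/N_1N_2)^{1/4}$ is absorbed by the weights in \eqref{eq:Pieces}.

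\begin{lem}\label{lem:Apriori}
For each fixed integer $A\geq0$, $\displaystyle\sumflat_{q\leq2Q}\E_q\int|\Lambda(f,\half+it)|^{10}(1+t^2)^A\,dt\lesssim Q$.
\end{lem}

\begin{proof}
Insert $(1-s_1^2)^A$ in \eqref{eq:Phi}. After ordering the variables, this changes only $\mathcal V_1$. By positivity $\E_q|\alpha(f)|^2\leq\cT_q(\alpha,\alpha)$. So \eqref{eq:Pieces}, Cauchy's inequality and Proposition \ref{prop:Off} give $\sum^\flat_{q\sim Q}|\Phi_q(\bx)|\lesssim Q$ when $\sum x_i=0$. Now use \eqref{eq:Inversion} and the maximum principle as before, and put $\bz=0$.
\end{proof}

\subsection{Removing the Oldforms}
We sieve in the manner of Iwaniec, Luo and Sarnak \cite{ILS}. Put $\bu=(s_1,\dots,s_5)$, $\bv=-(s_6,\dots,s_{10})$ and $\mathbf L(f)=\prod_iL(f,\half+u_i)L(\bar f,\half+v_i)$. For a prime $p$ define $U_0,U_1,U_2$ by
\begin{gather*}
\cL_pU_0=\sum_mh_m[1,p^m],\qquad\cL_pU_1=\sqrt p\sum_mh_{m+1}[1,p^m],\\
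\cL_pU_2=\sum_{b,m}s_{m+b+1,b+1}[p^b,p^m].
\end{gather*}
Summing the first two series in terms of Satake parameters shows that $U_0$ and $U_1/\sqrt p$ are fixed polynomials in $[1,p]$, $[p,1]$ and the $p^{-1/2-u_i}$. So is $U_2$, because $[p,1]U_2=1-U_0$. The polynomials $U_1$ and $U_2$ have no terms of degree less than $1$ and $2$ respectively in the $p^{-1/2-u_i}$.

Let $f$ be a newform of level prime to $p$. We evaluate $U_j$ at $(\bu,f)$, and let $U_j'$ be its value at $(\bv,\bar f)$. With $\omega_p=\sqrt p\,\overline{\lambda_f(p)}/(p+1)$, put
\[
E_p(f)=\frac1{p^2-1}\Big(U_0U_0'+\frac{(U_1-\omega_pU_0)(U_1'-\bar\omega_pU_0')}{1-|\omega_p|^2}\Big)+U_2U_2',\qquad E_e=\prod_{p\mid e}E_p.
\]
By Deligne's bound, $|\omega_p|^2\leq4p/(p+1)^2\leq p^{-1/6}$. Hence $E_e\ll e^{-2+\ep}$ for $e\leq2Q$ and $|\Re s_i|\leq1/\log Q$. The same definitions and bounds apply in the Haar model.

\begin{lem}\label{lem:Old}
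Let $q$ be squarefree, and let $H,H'$ be symbols $[b,m]$ with $(bm,q)=1$. If $\Re u_i,\Re v_i$ are large, then
\[
\cT_q\big(H'\cL(\bar\bv),H\cL(\bu)\big)=\sum_{de=q}\E_d\big[\overline{H'}H\,\mathbf L\,E_e\big].
\]
Moreover $\E_\infty\big[\mathbf L\prod_{p\mid q}(1-E_p)\big]=\mathcal Z_q(\bu,\bv)$ for $\Re u_i,\Re v_i>0$.
\end{lem}

\begin{proof}
Let $f$ be a newform of level $d$, and write $q=dge'$. It contributes to $\mathcal F_{q/g}$ through the span of the forms $f_n(z)=n^{k/2}f(nz)$ with $n\mid e'$. By the Rankin--Selberg method, the Gram matrix of the $f_n$ is a tensor product over $p\mid e'$, with $\|f_p\|=\|f\|$ and $\langle f_p,f\rangle=\omega_p\|f\|^2$. So at each $p$ we use the orthogonal basis $f$, $f_p-\omega_pf$. In passing from level $d$ to level $de'$, the harmonic weight is divided by $\prod_{p\mid e'}(p^2-1)$. Comparing Euler factors, we have
\[
(H\cL)_g(f_n)=H(f)\cL(f)\prod_{p\mid e'/n}U_0\prod_{p\mid n}U_1\prod_{p\mid g}U_2.
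\]
The first claim follows on summing over $ge'=e$.

For the second claim we need only consider the factor at $p\mid q$. By orthonormality, the local expectation of $\mathbf L(1-U_2U_2')$ is $\sum h_mh_m'$. In the rest of $\mathbf LE_p$, invariance under the centre of $U(2)$ leaves only the terms $h_mh_m'$. Writing $\lambda_m=\lambda(p^m)$, their coefficient is
\[
\frac1{p^2-1}\int_{SU(2)}\frac{\lambda_m^2+p\lambda_{m-1}^2-2\sqrt p\,\omega_p\lambda_m\lambda_{m-1}}{1-\omega_p^2}\,dg=\frac1{p-1}-\frac1{p^{m+1}}.
\]
Here we used $\lambda_1\lambda_m\lambda_{m-1}=\lambda_m^2+\lambda_{m-1}^2-1$ and the moments $\int\lambda_m^2(1-\omega_p^2)^{-1}dg=(1+p^{-1})\sum_{j=0}^mp^{-j}$ of the Plancherel measure. Subtracting gives \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Pointwise}]
Write $\mathbb T_q[X]=\sum_{de=q}\E_d[XE_e]$. By M\"obius inversion,
\begin{equation}\label{eq:Mobius}
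\E_q[\mathbf L]=\sum_{de=q}\mu(e)\,\mathbb T_d[\mathbf LE_e].
\end{equation}
For $e>Q^\eta$ put $\widetilde E_e=0$. For $e\leq Q^\eta$, expand each $(1-|\omega_p|^2)^{-1}$ in $E_e$ as a geometric series, and let $\widetilde E_e$ consist of the terms $\prod|\omega_p|^{2j_p}$ with $\prod p^{j_p}\leq Q^\eta$. Then, for $|\Re s_i|\leq1/\log Q$,
\begin{equation}\label{eq:Trunc}
\sumflat_{e\leq2Q}\sup|E_e-\widetilde E_e|\ll Q^{-\eta/7}.
\end{equation}
Insert \eqref{eq:Mobius} in \eqref{eq:Phi} and sum over $q\sim Q$. By \eqref{eq:Trunc}, H\"older's inequality and Lemma \ref{lem:Apriori}, replacing $E_e$ by $\widetilde E_e$ in \eqref{eq:Mobius} costs
\[
\ll Q^{-\eta/7}\sumflat_{d\leq2Q}\E_d\Big(\int|\Lambda(f,\half+it)|(1+|t|)^9\,dt\Big)^{10}\lesssim Q^{1-\eta/7}.
\]

Now $\widetilde E_e$ is a combination, with coefficients of total size $Q^{O(\eta)}$, of terms $\overline{H'}H\prod_ie_i^{-u_i}(e_i')^{-v_i}$. All the integers involved divide a power of $e$ and are at most $Q^{O(\eta)}$. The factors $e_i,e_i'$ merely shorten the $X_i$. Move the contours until $\Re u_i,\Re v_i$ are large, and apply Lemma \ref{lem:Old}. The decomposition \eqref{eq:Pieces} and Lemma \ref{lem:Admissible} then express the result in terms of $\cT_d(\alpha,\beta)$, with $\alpha,\beta$ admissible and independent of $d$. Here $d\sim Q/e$ and $(d,e)=1$. By Proposition \ref{prop:Off} with $Q/e$ in place of $Q$, we may replace $\mathbb T_d$ by $\E_\infty$ at a total cost of $Q^{47/48+O(\eta+\ep)}$.

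Finally move the contours to $\Re u_i=\Re v_i=1/\log Q$, where $\E_\infty|\mathbf L|\lesssim1$. By \eqref{eq:Trunc} we may restore $E_e$ at a cost $\lesssim Q^{1-\eta/7}$. The sum over $e\mid q$ now gives $\mathcal Z_q(\bu,\bv)$ by Lemma \ref{lem:Old}, and so the integral is $\Psi_{q,I_0}(\bx)$. The proposition follows for $\eta$ small enough.
\end{proof}

\section{The Off-Diagonal Terms}\label{sec:Off}

For integers $t\geq1$ and $h$, and for $\rho>0$, put
\[
\cA_\alpha(t,h,\rho)=\sum_{bc=t}\frac1c\sum_m\alpha(b,m)S(h,m;c)J\Big(\frac{\rho m}{c^2}\Big).
\]
For powers of two $P>0$ and $T\geq1$, define a smooth function on $\mathbb R/\Z$ by
\[
G^{\alpha,\beta}_{P,T}(\theta)=\sum_{T\leq t<2T}\sum_{h\in\Z}\psi\Big(\frac\rho P\Big)\overline{\cA_\alpha(t,h,\rho)}\cA_\beta(t,h,\rho),\qquad\rho=h+\theta t.
\]
Given $N$, we associate with $P$ and $T$ the quantities
\begin{equation}\label{eq:CkR}
C=\max(T,\sqrt{NP}),\qquad\kappa=\frac{\sqrt{NP}}C\leq1,\qquad R=\frac CP=\frac1\kappa\sqrt{\frac NP}.
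\end{equation}

\begin{lem}\label{lem:Exact}
Let $\alpha,\beta\ll Q^{O(1)}$ be supported on $b^2m\ll N\leq Q^{O(1)}$. Then
\[
\cT_q(\alpha,\beta)=\sum_\pm(\pm1)^k\sum_{b_1\equiv\pm b_2\,(q)}\sum_m\overline{\alpha(b_1,m)}\beta(b_2,m)+4\pi^2\sum_{P,T}\sum_{j\neq0}\widehat G^{\alpha,\beta}_{P,T}(jq).
\]
The Fourier coefficients satisfy
\begin{equation}\label{eq:Band}
\widehat G^{\alpha,\beta}_{P,T}(r)\ll_AQ^{O(1)}P\kappa^4(1+|r|/R)^{-A},
\end{equation}
where the exponent of $Q$ does not depend on $A$.
\end{lem}

\begin{proof}
Apply Petersson's formula \cite[Proposition 14.5]{IK} and sum over $\chi$ and $g$. The diagonal gives the first term. The rest is the sum over $b_1,b_2,m,n$ of $\overline{\alpha(b_1,m)}\beta(b_2,n)$ times
\begin{equation}\label{eq:Pet}
\sum_{c\neq0}\ \sum_{\substack{ad\equiv1\,(c)\\ b_1(c,d)\equiv b_2(0,1)\,(q)}}\frac{2\pi i^{-k}}c\,e\Big(\frac{ma+nd}c\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big).
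\end{equation}
Negative $c$ account for the parity condition on $\chi$. The congruence between vectors forces $(b_1,q)=(b_2,q)$, and this common value is $g$.

The data $(b_1,b_2,c,d\bmod c)$ parametrize the $SL_2(\Z)$-orbits of pairs of linearly independent row vectors in $\Z^2$, through the representatives $b_1(c,d)$, $b_2(0,1)$. Each orbit also contains a pair $(t,x_1)$, $(t,x_2)$ with $t\geq1$. This pair is unique up to adding the same multiple of $t$ to $x_1$ and $x_2$. The congruence says that $q$ divides $r=x_2-x_1\neq0$. Write $(t,x_i)=b_i(c_i,d_i)$, and choose $\gamma_i\in SL_2(\Z)$ with bottom row $(c_i,d_i)$. Then $a,c,d$ are entries of $\gamma_1\gamma_2^{-1}$, whence
\[
c=\frac{rt}{b_1b_2},\qquad\frac ac\equiv\frac{\overline{d_1}}{c_1}+\frac{b_1^2}{rt},\qquad\frac dc\equiv-\frac{\overline{d_2}}{c_2}+\frac{b_2^2}{rt}\pmod1.
\]
Weber's integral \cite[6.633.2]{GR} states that for $\Re w>0$,
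\[
\int_0^\infty e^{-wy}J_{k-1}(2\sqrt{Ay})J_{k-1}(2\sqrt{By})\,dy=w^{-1}e^{-(A+B)/w}I_{k-1}(2\sqrt{AB}/w).
\]
Letting $w\to2\pi ir/t$, we see that the summand in \eqref{eq:Pet} equals
\[
\frac{4\pi^2}{c_1c_2}\,e\Big(\frac{m\overline{d_1}}{c_1}-\frac{n\overline{d_2}}{c_2}\Big)\sum_P\int_0^\infty\psi\Big(\frac\rho P\Big)J\Big(\frac{\rho m}{c_1^2}\Big)J\Big(\frac{\rho n}{c_2^2}\Big)e\Big(-\frac{r\rho}t\Big)d\rho.
\]
By \eqref{eq:Bessel} and integration by parts, for $t\asymp T$ the integral is $\ll P\kappa^4(1+|r|/R)^{-A}$. This holds uniformly during the passage to the limit, and so justifies it. It also shows that the sum over all variables converges absolutely.

For fixed $t,r$ we sum over $x_1,x_2$ modulo $t$, detecting $x_2-x_1\equiv r$ by $t^{-1}\sum_{h\,(t)}e(h(x_1-x_2+r)/t)$. This produces $S(h,m;c_1)S(h,n;c_2)$ and the phase $e(-r(\rho-h)/t)$. The substitution $\rho=h+\theta t$ turns $t^{-1}\sum_{h\,(t)}\int d\rho$ into $\int_0^1d\theta\sum_{h\in\Z}$. Both claims follow.
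\end{proof}

Proposition \ref{prop:Off} will follow from the next two estimates, which are proved in Sections \ref{sec:Mean} and \ref{sec:Sup}. In both, $\alpha$ is $(N,Y)$-admissible and $N,Y,T,P,1/P\leq Q^{O(1)}$.

\begin{prop}\label{prop:Mean}
We have $\displaystyle\int_0^1G^{\alpha,\alpha}_{P,T}(\theta)\,d\theta\lesssim\kappa^2\min\big(P+1,\ P^{\frac76}N^{\frac16}+Y\sqrt{P/N}\big)$.
\end{prop}

\begin{prop}\label{prop:Sup}
We have $\displaystyle\sup_\theta G^{\alpha,\alpha}_{P,T}(\theta)\lesssim\kappa^2\big(P+N^{\frac15}+\sqrt{PY}+Y^2\sqrt{P/N}\big)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:Off}]
All the bounds below depend polynomially on the parameters, so we suppress factors $Z^{O(1)}$. Replacing $N$ by $N_1\leq N$ increases the bounds in Propositions \ref{prop:Mean} and \ref{prop:Sup} by at most $(N/N_1)^{1/2}$. Also $|G^{\alpha,\beta}|\leq G^{\alpha,\alpha}+G^{\beta,\beta}$. After dividing $\alpha$ by $(N/N_1)^{1/4}$ and $\beta$ by $(N/N_2)^{1/4}$, we may therefore use both bounds as stated for $|G|$, where $G=G^{\alpha,\beta}_{P,T}$.

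In the first term of Lemma \ref{lem:Exact}, the solutions of $b_1=\pm b_2$ give $\E_\infty[\bar\alpha\beta]$. By the divisor bound the others contribute $\lesssim1$ after summation over $q$. By \eqref{eq:Band} we may restrict to $T,P,1/P\leq Q^{O(1)}$, with an error $O(1)$, and then to $R\gtrsim Q$. Let $w_q=\mu^2(q)q^{i\tau}\mathbf 1((q,e)=1)$. It remains to show that
\[
\mathcal O=\sum_{q\sim Q}w_q\sum_{j\neq0}\widehat G(jq)\lesssim Q^{\frac{47}{48}}.
\]

\noindent\textbf{Case 1: $P\leq Q^{-5/12}$.} The inner sum is $q^{-1}\sum_{a\,(q)}G(a/q)-\int G$. At a fraction with reduced denominator $q'$ we have $\rho\in\frac1{q'}\Z$, so $G$ vanishes there unless $q'\geq1/(2P)$. The function $G_1=G^{\alpha,\alpha}+G^{\beta,\beta}$ is nonnegative, and its Fourier coefficients are negligible beyond $R'=Q^\ep R$. Hence, up to a negligible error,
\[
G_1(\theta)\ll\int_0^1G_1(\theta')\frac{R'}{(1+R'\|\theta-\theta'\|)^2}\,d\theta'.
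\]
By the spacing of Farey fractions, $\sum_{q'\sim Q'}\sum^*_{a\,(q')}G_1(a/q')\lesssim(Q'^2+R)\int G_1$. Each such fraction has total weight $\ll1/Q'$ in $\mathcal O$, and $1/P\ll Q'\ll Q$. Therefore
\[
\mathcal O\lesssim(Q+RP)\int G_1\lesssim\big(Q+\sqrt{NP}\big)\Big(P^{\frac76}N^{\frac16}+\frac YR\Big)\lesssim Q^{\frac{25}{24}}\big(Q^{-\frac5{72}}+Q^{-\frac16}\big)\ll Q^{\frac{35}{36}},
\]
by Proposition \ref{prop:Mean} and $Y\leq Q^{5/6}$.

\medskip\noindent\textbf{Case 2: $P>Q^{-5/12}$.} We truncate at $|j|\leq R'/Q$. Since $R\gtrsim Q$, we have $\kappa^2P\lesssim N/Q^2$. So Proposition \ref{prop:Sup} gives
\[
\sup|G|\lesssim\frac N{Q^2}+N^{\frac15}+\frac{\sqrt{NY}}Q+\frac{Y^2}Q\ll Q^{\frac32}N^{-\frac25}.
\]
Proposition \ref{prop:Mean} gives $R\int|G|\lesssim N/R+\sqrt{N/P}$. By Cauchy's inequality, the divisor bound and Parseval's identity, any sequence $w_q'$ satisfies
\begin{equation}\label{eq:L2}
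\Big|\sum_{q\sim Q}w_q'\sum_{j\neq0}\widehat G(jq)\Big|^2\lesssim\frac{\|w'\|_2^2}Q\,R\int|G|^2\lesssim\frac{\|w'\|_2^2}Q\Big(\frac{Q^{3/2}N^{3/5}}R+Q^{\frac{47}{24}}\Big).
\end{equation}
With $w'=w$ this suffices, unless $N>Q^{12/5}$ and $R<Q^{25/24}$.

In that range $\sup|G|\lesssim Q^{27/50}$. Write $\mu^2(q)=\sum_{u^2\mid q}\mu(u)$, and split $w=w'+w''$ according as $u>U$ or $u\leq U$, where $U=Q^{1/24}$. Then $\|w'\|_2^2\lesssim Q/U$, so by \eqref{eq:L2} the contribution of $w'$ is $\lesssim QU^{-1/2}=Q^{47/48}$. After M\"obius inversion of $(q,e)=1$, the sequence $w''$ is a sum of $\lesssim U$ sequences $\pm q^{i\tau}$ on arithmetic progressions. By partial summation, $\int_0^1|\sum_qw_q''e(q\theta)|\,d\theta\lesssim U$. Hence $w''$ contributes $\lesssim U(R/Q)\sup|G|\lesssim Q^{2/3}$.
\end{proof}

\section{Proof of Proposition \ref{prop:Mean}}\label{sec:Mean}

Open the Kloosterman sums and apply orthogonality in $h$ modulo $t$. This gives
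\[
\int_0^1G^{\alpha,\alpha}_{P,T}=\sum_{T\leq bc<2T}\frac1{c^2}\sumstar_{u\,(c)}\int\psi\Big(\frac\rho P\Big)\Big|\sum_m\alpha(b,m)e\Big(\frac{um}c\Big)J\Big(\frac{\rho m}{c^2}\Big)\Big|^2d\rho.
\]
Put $U=C/T$. By \eqref{eq:Bessel} and the second derivative test, on the range $x\asymp NP/T^2$ we can write $J(x)=\int\mathfrak j(\tau)x^{-i\tau}d\tau$ with $\mathfrak j(\tau)\ll\kappa^2U^{-1}(1+|\tau|/U)^{-A}$. Plancherel's theorem in $\log\rho$ gives, up to a negligible error,
\begin{equation}\label{eq:Sigma}
\int_0^1G^{\alpha,\alpha}_{P,T}\ll\frac{\kappa^6}N\sum_bb^2\Sigma_b,\qquad\Sigma_b=\sum_{c\leq2T/b}\ \sumstar_{u\,(c)}\int_{|\tau|\leq Q^\ep U}\Big|\sum_m\alpha(b,m)e\Big(\frac{um}c\Big)m^{-i\tau}\Big|^2d\tau.
\end{equation}
Gallagher's lemma \cite{Ga} and the additive large sieve give $\Sigma_b\lesssim(T^2U+N)b^{-4}$. Since $T^2U\leq C^2=NP/\kappa^2$, the first bound follows.

For the second bound we pass to characters modulo $c$. If $\chi'$ is induced by the primitive character $\chi$ modulo $\ell$, then
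\[
\sum_{u\,(c)}\chi'(u)e\Big(\frac{um}c\Big)=\tau(\chi)\sum_{g\mid(m,c/\ell)}g\,\mu\Big(\frac c{\ell g}\Big)\chi\Big(\frac c{\ell g}\Big)\bar\chi\Big(\frac mg\Big),
\]
where $\tau(\chi)$ is the Gauss sum. We apply \eqref{eq:bg} to $\alpha(b,gm)$. By Mellin inversion,
\[
\sum_ma_\bX(m)\chi(m)m^{-i\tau}=\frac1{(2\pi i)^5}\int_{\Re\bs=2}\Delta(\bs)\widetilde{W_0}(\bs)\prod_{i=1}^5X_i^{s_i-\frac12}L(s_i+i\tau,\chi)\,d\bs.
\]
Move all contours to $\Re s_i=\half$. There are poles only for $\ell=1$, and because of the factor $\Delta(\bs)$ a residue can be taken in at most one variable. So, uniformly for $X_i\leq Y$, the sum is bounded by
\[
\mathcal M(\chi,\tau)=\int|L(\half+i\tau+iy,\chi)|^5\frac{dy}{(1+|y|)^A}+\mathbf 1(\ell=1)\frac{\sqrt Y}{(1+|\tau|)^A}.
\]
Summing over the multiples $c$ of $\ell$, we obtain
\[
b^2\Sigma_b\lesssim\sum_{\ell\leq2T/b}\frac T{b\ell}\sumstar_{\chi\,(\ell)}\int_{|\tau|\leq Q^\ep U}\mathcal M(\chi,\tau)^2\,d\tau.
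\]
The approximate functional equation and the hybrid large sieve \cite{Ga} give the classical bound
\[
\sum_{\ell\leq L}\ \sumstar_{\chi\,(\ell)}\int_{-U}^U|L(\half+i\tau,\chi)|^8\,d\tau\ll(LU)^{2+\ep}.
\]
Petrow and Young \cite{PY} proved that $L(\half+i\tau,\chi)\ll(\ell(1+|\tau|))^{1/6+\ep}$. The corresponding tenth moment is therefore $\ll(LU)^{7/3+\ep}$. Hence $b^2\Sigma_b\lesssim(C/b)^{7/3}+CY/b$, and the second bound follows from \eqref{eq:Sigma} and $C=\sqrt{NP}/\kappa$. \qed

\section{Proof of Proposition \ref{prop:Sup}}\label{sec:Sup}

\subsection{Preliminary Lemmas}
The first lemma is Young's large sieve for rationals \cite[Theorem 1.3]{Young}.

\begin{lem}\label{lem:Young}
For $K,n\geq1$ and any complex numbers $z_{a,b}$,
\[
\sum_{c\leq K}\ \sumstar_{\chi\,(c)}\Big|\sum_{\substack{0<|ab|\leq n\\(a,b)=1}}z_{a,b}\,\chi(a)\bar\chi(b)\Big|^2\ll(K^2+n)^{1+\ep}\sum_{a,b}|z_{a,b}|^2.
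\]
\end{lem}

A symmetric convex body of area $n$ in the plane that contains two independent vectors of $\Z^2$ contains $O(n)$ lattice points. In particular, every such body contains $O(1+n)$ primitive vectors.

\begin{lem}\label{lem:Det}
Let $\mathcal B$ be a symmetric convex body in $\mathbb R^2$ and $\mathcal B'$ a dilate of it, with areas $n,n'\leq Q^{O(1)}$. Let $x_v$ and $y_{v'}$ be supported on the primitive vectors of $\Z^2$ in $\mathcal B$ and $\mathcal B'$ respectively. To each $v$ attach a positive integer $t_v\leq Q^{O(1)}$. Let $w$ be smooth and supported on $[\frac14,4]$, with $w^{(j)}\lesssim1$ for $j\leq4$. Then for $0<K\leq Q^{O(1)}$,
\[
\sum_{\det(v,v')\neq0}x_vy_{v'}\sum_{\substack{\ell\mid\det(v,v')\\(\ell,t_v)=1}}(\partial w)\Big(\frac\ell K\Big)\lesssim\frac{(K^2+n)^{1/2}(K^2+n')^{1/2}}K\,\|x\|_2\|y\|_2.
\]
\end{lem}

\begin{proof}
We may assume $K\geq\frac14$. We may include the terms $v'=\pm v$, which contribute $\lesssim K\|x\|_2\|y\|_2$. Use a basis of $\Z^2$ that is reduced with respect to $\mathcal B$. By Minkowski's second theorem, the coordinates of $v=(a,b)$ and $v'=(a',b')$ then satisfy $|ab|\ll n$ and $|a'b'|\ll n'$. By the divisor bound, the four vectors with $ab=0$ contribute $\lesssim(K^2+n')^{1/2}\|x\|_2\|y\|_2$. We discard them, and likewise those with $a'b'=0$.

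Suppose that $\ell\mid ab'-a'b$. By primitivity, $\ell_1=(\ell,a)=(\ell,a')$ and $\ell_2=(\ell,b)=(\ell,b')$. Write $\ell=\ell_0\ell_1\ell_2$, $a=\ell_1a_0$, $b=\ell_2b_0$, and similarly for $v'$. The conditions on $\ell_0$ are $(\ell_0,\mathfrak n\mathfrak n')=1$ and $a_0b_0'\equiv a_0'b_0\pmod{\ell_0}$, where $\mathfrak n=t_va_0b_0$ and $\mathfrak n'=a_0'b_0'$. Detect the congruence by characters, and write $\ell_0=cj$, where $c$ is the conductor. With $K_0=K/\ell_1\ell_2$, the sum over $\ell_0$ is
\[
\sum_{\substack{c\leq4K_0\\(c,t_v)=1}}\ \sumstar_{\chi\,(c)}\chi(a_0b_0')\bar\chi(a_0'b_0)\sum_{(j,\mathfrak n\mathfrak n')=1}\frac{(\partial w)(cj/K_0)}{\phi(cj)}.
\]
Here we may assume $(c,\mathfrak n\mathfrak n')=1$, and then the sum over $j$ equals
\[
-\frac1{2\pi i\,\phi(c)}\int_{(1)}s\,\widetilde w(s)\Big(\frac{K_0}c\Big)^s\zeta(1+s)\prod_{p\nmid c}\Big(1+\frac{p^{-1-s}}{p-1}\Big)\,\mathfrak f(\mathfrak n\mathfrak n')\,ds,
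\]
where $\mathfrak f(\mathfrak n)=\prod_{p\mid\mathfrak n}(1-p^{-1-s})\big(1+\frac{p^{-1-s}}{p-1}\big)^{-1}$. The factor $s$ cancels the pole of $\zeta$, so we may move to $\Re s=-1+\ep$. There $\phi(c)^{-1}(K_0/c)^s\lesssim1/K_0$, however small $c$ is, and $|\mathfrak f(p)|\asymp_\ep1$.

We separate $v$, $v'$ and $c$ by means of
\[
\mathfrak f(\mathfrak n\mathfrak n')=\mathfrak f(\mathfrak n)\mathfrak f(\mathfrak n')\sum_{e\mid(\mathfrak n,\mathfrak n')}\mu^2(e)\prod_{p\mid e}\Big(\frac1{\mathfrak f(p)}-1\Big),\qquad\mathbf 1((c,t_v)=1)=\sum_{u\mid(c,t_v)}\mu(u).
\]
Each $v$ occurs for $\lesssim1$ choices of $(\ell_1,\ell_2,e,u)$, each $v'$ for $\lesssim1$ choices of $(\ell_1,\ell_2,e)$, and each $c$ for $\lesssim1$ choices of $u$. By Cauchy's inequality and Lemma \ref{lem:Young}, the whole sum is
\[
\lesssim\|x\|_2\|y\|_2\max_{\ell_1\ell_2\leq4K}\frac1{K_0}\Big(K_0^2+\frac n{\ell_1\ell_2}\Big)^{\frac12}\Big(K_0^2+\frac{n'}{\ell_1\ell_2}\Big)^{\frac12}.
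\]
The maximum is attained at $\ell_1=\ell_2=1$.
\end{proof}

\subsection{Removing Common Factors}
In $G^{\alpha,\alpha}_{P,T}$ the argument of $J$ is $\asymp NP/T^2$. So we may replace $J$ by $\cJ(x)=J(x)\psi(x/x_0)$, for one of boundedly many $x_0\asymp NP/T^2$. Then $\kappa\asymp\min(1,\sqrt{x_0})$. From now on $W$, $Y$, $x_0$ and $\kappa$ are fixed, while $\bX$ and $P$ vary. Define
\[
\cG(\bX,P)=\sup_\theta\sum_{\substack{t\geq1,\ h\in\Z\\P/2\leq\rho\leq2P}}\Big|\frac1t\sum_ma_\bX(m)S(hm,1;t)\cJ\Big(\frac{\rho m}{t^2}\Big)\Big|^2,\qquad\rho=h+\theta t,
\]
and
\[
\cE(N,P)=P+N^{\frac15}+\sqrt{PY}+Y^2(P/N)^{\frac12-\ep}.
\]
For positive integers $b,g,d$ we have
\begin{equation}\label{eq:Scaling}
\frac1{b^2gd}\,\cE\Big(\frac N{b^2gd},\frac{Pd}g\Big)\leq\frac{\cE(N,P)}{b^{1+2\ep}g}.
\end{equation}
Fix a large $A$. Let $\Xi$ be the least number such that $\cG(\bX,P)\leq\Xi\kappa^2\cE(X_1\cdots X_5,P)$ whenever $X_i\leq Y$ and $X_1\cdots X_5P\leq Q^A$. Trivial estimates show that $\Xi$ is finite.

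Selberg's identity states that
\begin{equation}\label{eq:Selberg}
S(h,m;c)=\sum_{g\mid(h,m,c)}g\,S(hm/g^2,1;c/g).
\end{equation}
Apply it in $\cA_\alpha$, and then use \eqref{eq:bg}. For $bg\mid t$ and $g\mid h$, we obtain $(b^2gd)^{-1/2}$ times the inner sum of $\cG$, evaluated at $(t/bg,\,hd/g,\,\rho d/g)$. This triple again satisfies a relation $\rho=h+\theta t$, with $bd\theta$ in place of $\theta$. By Cauchy's inequality over the divisors of $t$ and by \eqref{eq:Scaling},
\[
G^{\alpha,\alpha}_{P,T}(\theta)\lesssim\Xi\kappa^2\cE(N,P).
\]
So it suffices to show that $\Xi\lesssim1$. From now on $N=X_1\cdots X_5$.

Let $\cG^*$ be defined like $\cG$, but with $(h,t)=1$. In $\cG$ write $e=(h,t)$, $t=et_0$ and $h=eh_0$. Since $S(y,1;t)=0$ when $p\mid y$ and $p^2\mid t$, we may assume that $e$ is squarefree and prime to $t_0$. Choose $0\leq a<e$ so that $h_1=(h_0-at_0)/e$ is an integer. Then $(h_1,t_0)=1$, and by twisted multiplicativity
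\[
S(hm,1;t)=\mu(e)S(h_1m,1;t_0),\qquad\frac\rho{e^2}=h_1+\frac{\theta+a}e\,t_0.
\]
There are $e$ values of $a$, and $t^{-2}=e^{-2}t_0^{-2}$. Hence
\begin{equation}\label{eq:Prim}
\cG(\bX,P)\leq\sum_{e\leq Q^{O(1)}}\frac1e\,\cG^*(\bX,P/e^2).
\end{equation}

Now let $(h,t)=1$. Label the variables so that $X_2\geq X_1\geq X_3,X_4,X_5$, and put $y=hm_1m_3m_4m_5$. By \eqref{eq:Selberg},
\[
S(ym_2,1;t)=\sum_{\substack{b\mid(y,m_2,t)\\b\leq Q^\ep}}\mu(b)\,b\,S\Big(\frac yb,\frac{m_2}b;\frac tb\Big)-\sum_{\substack{b\mid(y,m_2,t)\\b>Q^\ep}}\Big(\sum_{\substack{e\mid b\\e\leq Q^\ep}}\mu(e)\Big)b\,S\Big(\frac{ym_2}{b^2},1;\frac tb\Big).
\]
In both sums $b\mid m_1m_3m_4m_5$, and we detect this by \eqref{eq:nu}. This produces a factor $(b^2d)^{-1/2}$, where $d\mid b^3$. It replaces $(t,h,\rho)$ by $(t/b,hd,\rho d)$, and $\bX$ by some $\bX'$ with $X_i/b\leq X_i'\leq X_i$ and $X_1'\cdots X_5'=N/b^2d$. The terms with $b>Q^\ep$ are thus of the type occurring in $\cG(\bX',Pd)$. Cauchy's inequality loses only divisor functions, so by \eqref{eq:Scaling} these terms contribute at most $Q^{-2\ep^2+o(1)}\Xi\kappa^2\cE(N,P)$ to $\cG^*$. The terms with $b\leq Q^\ep$ are covered by the following lemma.

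\begin{lem}\label{lem:Key}
Suppose that $X_3,X_4,X_5\lesssim X_1\lesssim X_2\leq Y$ and $NP\leq Q^A$. For $v=(t,h)$ and $\rho=h+\theta t$, put
\[
\cA(v)=\frac1{t\sqrt N}\sum_{\mathbf m}W\Big(\frac{\mathbf m}\bX\Big)S(hm_1m_3m_4m_5,m_2;t)\,\cJ\Big(\frac{\rho m_1\cdots m_5}{t^2}\Big).
\]
Then, uniformly in $\theta$, the sum of $|\cA(v)|^2$ over $P/2\leq\rho\leq2P$ and $(h,t)\leq Q^{3\ep}$ is $\lesssim\kappa^2\cE(N,P)$.
\end{lem}

Granting this, \eqref{eq:Prim} gives $\Xi\leq Q^{O(\ep)}+Q^{-2\ep^2+o(1)}\Xi$. Hence $\Xi\lesssim1$, and Proposition \ref{prop:Sup} follows. It remains to prove Lemma \ref{lem:Key}.

\subsection{Poisson Summation}
We have $t\asymp T$, where now $T=\sqrt{NP/x_0}$. Let $C$ be as in \eqref{eq:CkR}, and put
\[
d=m_3m_4m_5,\qquad B=X_3X_4X_5,\qquad L=C/X_2.
\]
The number of vectors $v$ in the sum is $\lesssim1+CP$. Poisson summation in $m_1,m_2$ modulo $t$ gives
\[
\cA(v)=\frac1{t\sqrt N}\sum_{m_3,m_4,m_5}\sum_{\substack{\ell\ell'\equiv hd\,(t)\\(\ell,t)=1}}\iint W\Big(\frac{y_1}{X_1},\frac{y_2}{X_2},\frac{m_3}{X_3},\dots\Big)\cJ\Big(\frac{\rho dy_1y_2}{t^2}\Big)e\Big(-\frac{\ell'y_1+\ell y_2}t\Big)dy_1\,dy_2.
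\]
With negligible error we may restrict to $\ell,\ell'\ll Q^{O(1)}$.

The term $\ell=0$ occurs only for $t=1$, so that $NP\asymp x_0$. If $x_0>Q^\ep$, it is negligible by the oscillation of $\cJ$. If $x_0\leq Q^\ep<X_1$, only $\ell'=0$ matters. That term vanishes, because $W$ is in the image of $\partial_1-\partial_2$, which annihilates functions of $y_1y_2$. In the remaining case $N\lesssim Y$ and $P\lesssim1$. The contribution to $\sum|\cA(v)|^2$ is then trivially $\lesssim\kappa^4N\lesssim\kappa^2Y^2\sqrt{P/N}$, which is acceptable.

Negative $\ell$ are treated like positive ones after complex conjugation, so let $\ell>0$. Define $h'$ by $\ell\ell'=hd-h't$, and put
\[
v'=(d,h'),\qquad D=hd-h't,\qquad\sigma=\theta+\frac ht=\frac\rho t,\qquad\sigma'=\theta+\frac{h'}d.
\]
Substituting $y_1=\ell z_1/d$ and $y_2=tz_2/\ell$, we must bound in mean square
\begin{equation}\label{eq:Dual}
N^{-\frac12}\sum_{m_3,m_4,m_5}\ \sum_{h'}\sum_{\substack{\ell\mid D\\(\ell,t)=1}}\Omega_W,
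\end{equation}
where
\[
\Omega_W=\frac1d\iint W\Big(\frac{\ell z_1}{dX_1},\frac{tz_2}{\ell X_2},\frac{m_3}{X_3},\frac{m_4}{X_4},\frac{m_5}{X_5}\Big)\cJ(\sigma z_1z_2)\,e\big((\sigma'-\sigma)z_1-z_2\big)\,dz_1\,dz_2.
\]
We regard $\Omega_W$ as a function of independent real variables $\ell,m_3,m_4,m_5,t,\sigma,\sigma'$. Then for $i=3,4,5$,
\begin{equation}\label{eq:Operators}
\begin{gathered}
\partial_\ell\Omega_W=\Omega_{(\partial_1-\partial_2)W},\qquad(\partial_{m_i}+1)\Omega_W=\Omega_{(\partial_i-\partial_1)W},\\
(\partial_{m_i}+\partial_\ell+1)\Omega_W=\Omega_{(\partial_i-\partial_2)W}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:Omega}
Let $W$ be any smooth function supported on $[\half,2]^5$ with each derivative $O(1)$. Let $\ell\asymp K$, $t\asymp T$ and $\sigma\asymp P/T$, and put $\xi=K/(BX_1)$. Then $\Omega_W\lesssim\kappa^2X_1/L$. Moreover $\Omega_W$ is negligible unless
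\[
\text{\rm(a)}\ \ x_0\leq Q^\ep,\ K\lesssim L,\ |\sigma'-\sigma|\lesssim\xi,\qquad\text{or}\qquad\text{\rm(b)}\ \ x_0>Q^\ep,\ K\asymp L,\ |\sigma'|\lesssim\xi.
\]
In these ranges, each application of $\partial_\ell$, $\partial_{m_i}$, $\partial_t$ or $\xi\frac\partial{\partial\sigma'}$ costs a factor $\lesssim1$ in the bound. The same holds for $\min(\xi,\sigma)\frac\partial{\partial\sigma}$ in case {\rm(a)}, and for $\partial_\sigma$ in case {\rm(b)}.
\end{lem}

\begin{proof}
We have $z_1\asymp1/\xi$ and $z_2\asymp KX_2/T$. If $x_0\leq Q^\ep$, then $T\leq C\lesssim T$. The bound is then trivial, and (a) follows from \eqref{eq:Bessel} by integration by parts.

If $x_0>Q^\ep$, insert the second formula of \eqref{eq:Bessel}. The phase becomes $\sigma'z_1-(\sqrt{z_2}\mp\sqrt{\sigma z_1})^2$, where $z_2\asymp\sqrt{x_0}K/L$ and $\sigma z_1\asymp\sqrt{x_0}L/K$. The integral over $z_2$ is negligible unless $K\asymp L$. In that case put $\sqrt{z_2}=u\pm\sqrt{\sigma z_1}$. The integral over $z_2$ becomes $e(\sigma'z_1)\int F(u,z_1)e(-u^2)\,du$. Here every $\partial_{z_1}^jF$ is compactly supported and has total variation $O(1)$ in $u$. Since Fresnel integrals are bounded, every derivative $\partial_{z_1}^j$ of the integral over $u$ is $O(1)$. Hence $\Omega_W\ll(B\xi)^{-1}(1+|\sigma'|/\xi)^{-A}$, which gives the bound and (b).

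The operators $\partial_\ell$, $\partial_{m_i}$, $\partial_t$ and $\xi\frac\partial{\partial\sigma'}$ replace $W$ by functions of the same kind. So does $\partial_\sigma+\partial_{\sigma'}$, as one sees by rescaling $z_1$. The derivative bounds follow.
\end{proof}

We may therefore assume $L\gtrsim1$, that is, $C\gtrsim X_2$. In both cases $\xi\lesssim C/N$ and $|\sigma'|\lesssim C/N$. Thus the relevant $v'$ lie in a parallelogram
\[
|d|\ll B,\qquad|h'+\theta d|\lesssim BC/N,
\]
of area $\lesssim B^2C/N$. Let $v_*=(d_*,h_*)$, with $d_*\geq0$, be a shortest nonzero lattice vector for the norm it defines. By the remark before Lemma \ref{lem:Det}, for every $g\geq1$ we have
\begin{equation}\label{eq:Count}
\#\{v'\text{ in the parallelogram}:\ v'\notin\Z v_*,\ \gcd(d,h')=g\}\lesssim\frac{B^2C}{g^2N}.
\end{equation}
We write \eqref{eq:Dual} as $\cA_0+\cA_1+\cA_2$. Here $\cA_0$ contains the terms with $D=0$, $\cA_1$ those with $D\neq0$ and $v'\in\Z v_*$, and $\cA_2$ the rest.

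\subsection{The Contribution of $\cA_0$}
Here $\sigma'=\sigma$. In case (b) we have $\sigma/\xi\asymp\sqrt{x_0}$. So in either case we may assume $x_0\lesssim1$, and then $T\gtrsim C$. Since $t\mid hd$ and $(h,t)\lesssim1$, there are $\lesssim B/C$ choices of $(m_3,m_4,m_5,h')$. There are $\lesssim L$ choices of $\ell$. Hence $\cA_0\lesssim\kappa^2\sqrt N/(CX_2)$, and
\[
\sum_v|\cA_0|^2\lesssim\kappa^4(1+CP)\frac N{C^2X_2^2}\lesssim\kappa^4\Big(\frac N{X_2^4}+\frac C{X_2^2}\Big).
\]
The ordering of the $X_i$ gives $X_1^4X_2\gtrsim N$ and $X_2^2\gtrsim X_1X_2\gtrsim N^{2/5}$. Also $C\asymp\sqrt{NP}/\kappa$. Therefore
\begin{equation}\label{eq:Final}
\frac N{X_2^4}\lesssim\frac{B^2}N\lesssim N^{\frac15},\qquad\frac C{X_2^2}\lesssim\frac C{X_1^2}\lesssim\frac{\sqrt{PY}}\kappa,\qquad\frac{C^2}N\ll\frac P{\kappa^2}.
\end{equation}
So $\sum|\cA_0|^2\lesssim\kappa^2\cE(N,P)$.

\subsection{The Contribution of $\cA_1$}
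Fix $v$. We may assume that $d_*\geq1$ and $D_*=hd_*-h_*t\neq0$. On the ray $\sigma'$ is constant, and the summation conditions are
\begin{equation}\label{eq:Ray}
d_*\mid d,\qquad\ell\mid D_*d/d_*,\qquad(\ell,t)=1.
\end{equation}
Since $W$ is a Vandermonde weight, \eqref{eq:Operators} gives
\[
\Omega_W=\prod_{i=3}^5(\partial_{m_i}+1)(\partial_{m_i}+\partial_\ell+1)\sum_K\psi\Big(\frac\ell K\Big)\Omega_{W_1}
\]
for some $W_1$ as in Lemma \ref{lem:Omega}. For each dyadic $K\lesssim L$, apply Mellin inversion in $m_3,m_4,m_5,\ell$, with dual variables $s_3,s_4,s_5,u$. The Mellin transform is entire and divisible by $\prod_i(1-s_i)(1-s_i-u)$. The associated Dirichlet series is
\[
\sum_{\eqref{eq:Ray}}m_3^{-s_3}m_4^{-s_4}m_5^{-s_5}\ell^{-u}=\mathcal R(\bs,u)\prod_{i=3}^5\zeta(s_i)\zeta(s_i+u).
\]
Let $\Re u=0$ and $\Re s_i\geq\half+\ep$. For $p\nmid td_*D_*$, the Euler factor on the left is $1+(1+p^{-u})\sum_ip^{-s_i}+O(p^{-1-2\ep})$. For the other $p$ it is $O(1+\operatorname{ord}_pD_*)$. So $\mathcal R$ is holomorphic in $\bs$ and $\lesssim1$ in this region. All the poles are cancelled, and we move to $\Re s_i=\half+\ep$. By Lemma \ref{lem:Omega}, we get $\cA_1\lesssim\kappa^2N^{-1/2}(X_1/L)B^{1/2}$. Hence
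\[
\sum_v|\cA_1|^2\lesssim\kappa^4(1+CP)\frac{X_1X_2}{C^2}\lesssim\kappa^4\big(1+Y^2\sqrt{P/N}\big)\lesssim\kappa^2\cE(N,P).
\]

\subsection{The Contribution of $\cA_2$}
By duality it suffices to bound $\sum_vx_v\cA_2(v)$ for $\|x\|_2=1$. By \eqref{eq:Operators},
\[
\Omega_W=\sum_K\partial_\ell\big(\psi(\ell/K)\Omega_{W_2}\big)
\]
for some $W_2$ as in Lemma \ref{lem:Omega}. Fix $K$, and use a smooth partition of unity to localize $\sigma'$ to intervals of length $\xi$, with centres $\sigma_0$.

In case (a) we may restrict $v$ to $|\sigma-\sigma_0|\lesssim\xi$. In case (b) we have $|\sigma_0|\lesssim\xi$ and $\rho\ll P\asymp C\xi$. In both cases, each $v$ occurs for $\lesssim1$ values of $\sigma_0$, and it lies in the parallelogram
\[
|t|\lesssim C,\qquad|h+(\theta-\sigma_0)t|\lesssim C\xi.
\]
The vector $v'$ lies in the dilate of this parallelogram by $B/C$. The two areas are $n\lesssim C^2\xi$ and $n'\lesssim B^2\xi$.

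By Lemma \ref{lem:Omega}, the localized function $\psi(\ell/K)\Omega_{W_2}$ is smooth in each of its seven variables on the scale of the range of that variable, up to factors $Q^{O(\ep)}$. By Fourier inversion it is a superposition, of total mass $\lesssim\kappa^2X_1/L$, of products of bounded functions of one variable. The factor involving $\ell$ is $w(\ell/K)$, with $w$ as in Lemma \ref{lem:Det}. We absorb the factors involving $t,\sigma$ into $x_v$. The other factors, summed over $m_3m_4m_5=d$, give coefficients $y_{v'}\lesssim1$.

Write $v=g_0v_0$ and $v'=gv_0'$ with $v_0,v_0'$ primitive, so that $g_0\lesssim1$. Fix $g_0$, $g$ and $g_1=(\ell,g_0g)$. The conditions on $\ell$ become $(g_1,t)=1$, together with
\[
\frac\ell{g_1}\ \Big|\ \det(v_0,v_0'),\qquad\Big(\frac\ell{g_1},\frac{tg_0g}{g_1}\Big)=1.
\]
We apply Lemma \ref{lem:Det} with $K/g_1$ in place of $K$, and with areas $n$ and $n'/g^2$. Since $g_1\leq g_0g$, the constant it gives is $\lesssim\mathcal N$, where
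\[
\mathcal N^2=\frac{(K^2+n)(K^2+n')}{K^2}\lesssim K^2+(C^2+B^2)\xi+\frac{C^2}{X_1^2}\lesssim C\Big(\frac C{X_1^2}+\frac{C^2}N+\frac{B^2}N\Big).
\]
Sum over $\sigma_0$ by Cauchy's inequality, and then over $g\ll B$ using \eqref{eq:Count}. This gives
\[
\sum_vx_v\cA_2(v)\lesssim\frac{\kappa^2X_1}{L\sqrt N}\,\mathcal N\sum_{g\ll B}\Big(\frac{B^2C}{g^2N}\Big)^{\frac12}\lesssim\frac{\kappa^2\mathcal N}{\sqrt C}.
\]
By \eqref{eq:Final} we conclude that
\[
\sum_v|\cA_2|^2\lesssim\kappa^4\Big(\frac C{X_1^2}+\frac{C^2}N+\frac{B^2}N\Big)\lesssim\kappa^2\cE(N,P).
\]
This proves Lemma \ref{lem:Key}, and completes the proofs of Proposition \ref{prop:Sup} and of Theorems \ref{thm:Main} and \ref{thm:Central}. \qed

\begin{thebibliography}{99}

\bibitem{BT} S.~Baluyot and C.~L. Turnage-Butterbaugh. Twisted $2k$th moments of primitive Dirichlet $L$-functions: beyond the diagonal. arXiv:2205.00641.

\bibitem{CL6} V.~Chandee and X.~Li. The sixth moment of automorphic $L$-functions. \emph{Algebra Number Theory}, 11:583--633, 2017.

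\bibitem{CL8} V.~Chandee and X.~Li. The eighth moment of the family of $\Gamma_1(q)$-automorphic $L$-functions. \emph{Int. Math. Res. Not.}, 2020. arXiv:1708.08410.

\bibitem{CLMR} V.~Chandee, X.~Li, K.~Matom\"aki, and M.~Radziwi\l\l. The eighth moment of Dirichlet $L$-functions II. arXiv:2307.13194.

\bibitem{CFKRS} J.~B. Conrey, D.~W. Farmer, J.~P. Keating, M.~O. Rubinstein, and N.~C. Snaith. Integral moments of $L$-functions. \emph{Proc. London Math. Soc.}, 91:33--104, 2005.

\bibitem{CF} J.~B. Conrey and A.~Fazzari. Averages of long Dirichlet polynomials with modular coefficients. arXiv:2207.12989.

\bibitem{CIS} J.~B. Conrey, H.~Iwaniec, and K.~Soundararajan. The sixth power moment of Dirichlet $L$-functions. \emph{Geom. Funct. Anal.}, 22:1257--1288, 2012.

\bibitem{CR} J.~B. Conrey and B.~Rodgers. Averages of quadratic twists of long Dirichlet polynomials. arXiv:2208.01783.

\bibitem{Dj} G.~Djankovi\'c. The sixth moment of the family of $\Gamma_1(q)$-automorphic $L$-functions. \emph{Arch. Math.}, 97:535--547, 2011.

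\bibitem{Ga} P.~X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.}, 11:329--339, 1970.

\bibitem{GR} I.~S. Gradshteyn and I.~M. Ryzhik. \emph{Table of Integrals, Series, and Products}. Academic Press, seventh edition, 2007.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem{IL} H.~Iwaniec and X.~Li. The orthogonality of Hecke eigenvalues. \emph{Compos. Math.}, 143:541--565, 2007.

\bibitem{ILS} H.~Iwaniec, W.~Luo, and P.~Sarnak. Low lying zeros of families of $L$-functions. \emph{Publ. Math. IH\'ES}, 91:55--131, 2000.

\bibitem{PY} I.~Petrow and M.~P. Young. The fourth moment of Dirichlet $L$-functions along a coset and the Weyl bound. \emph{Duke Math. J.}, 172:1879--1960, 2023.

\bibitem{St} J.~Stucky. The sixth moment of automorphic $L$-functions. arXiv:2110.09614.

\bibitem{Young} M.~P. Young. The large sieve for self-dual Eisenstein series of varying levels. arXiv:2208.03358.

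\end{thebibliography}
\end{document}
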